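\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmn}{Theorem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}

\begin{document}

\title[Components of crystalline deformation spaces]
{On the connected components of crystalline deformation spaces for reductive groups}
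\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to finite extension of the base field, the connected components of the crystalline and semistable deformation spaces of local Galois representations with values in a connected reductive group. The group, the prime and the Hodge type are arbitrary. As an application, we show that a potentially crystalline representation, restricted to an open subgroup, can be deformed to an abelian one inside its own algebraic monodromy group.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a finite extension of $\Qp$ with absolute Galois group $\Gamma_K$. Let $G$ be a split connected reductive group over $\Z_p$ with maximal torus $T$ and simple roots $\Delta$. A de Rham representation $\rho:\Gamma_K\to G(\Qb)$ has a Hodge type $\mu=(\mu_\tau)_{\tau:K\to\Qb}$, consisting of dominant cocharacters, and a dominant Newton point $\nu(\rho)\in X_*(T)_{\mathbb Q}$. If $\bar\mu$ is the average of the $\mu_\tau$, then
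\[
 \bar\mu-\nu(\rho)=\sum_{\alpha\in J(\rho)}c_\alpha\alpha^\vee\qquad(c_\alpha>0)
\]
for a subset $J(\rho)\subset\Delta$. It records where the Newton polygon does not touch the Hodge polygon, and it is empty in the ordinary case. We call $J\subset\Delta$ \emph{admissible} if every connected component of $J$ in the Dynkin diagram contains a root $\alpha$ with $\langle\alpha,\bar\mu\rangle>0$.

For $K'/K$ finite, let $X^{\cris}_{K'}\subset X^{\st}_{K'}$ be the rigid spaces of crystalline and of semistable lifts of the trivial representation $\Gamma_{K'}\to G(\overline\F_p)$, with the Hodge type induced by $\mu$. If $K'$ is large, $\rho$ gives a point of $X^{\st}_{K'}$. Modularity lifting theorems transport information along the components of such spaces, and they allow the base field to be extended. We determine the connected components up to such extensions.

\begin{thmn}
Let $\rho_1,\rho_2:\Gamma_K\to G(\Qb)$ be potentially crystalline (resp.\ de Rham) of Hodge type $\mu$.
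\begin{enumerate}
\item They lie on the same connected component of $X^{\cris}_{K'}$ (resp.\ $X^{\st}_{K'}$) for some finite $K'/K$ if and only if $J(\rho_1)=J(\rho_2)$.
\item For $K'$ large, the component of $\rho_1$ contains a crystalline representation with values in $T$.
\item For $K'$ large, the values of $J$ on either space are exactly the admissible subsets of $\Delta$.
\end{enumerate}
\end{thmn}

As $X^{\cris}_{K'}$ is smooth, its connected components are its irreducible components. We make no claim about the irreducible components of $X^{\st}_{K'}$.

For $GL_2$ and weights $\{0,1\}$, the theorem is the division into an ordinary and a non-ordinary component, due to Kisin, Gee and Imai \cite{Ki3,Gee,Ima}; see also \cite{GK}. For $GL_n$, the crystalline case of (2) is potential diagonalizability in the sense of \cite{BGGT}. This was proved for ordinary representations and for small weights over unramified fields in \cite{BGGT,GL,Bar}, and for $GL_3$, weights $(2,1,0)$ and $p\geq5$ by Bartlett, Le Hung and Levin \cite{BLL}. For general $G$, Levin \cite{Lev} identified the components for minuscule $\mu$ with those of a Kisin variety, Levin and Wang-Erickson \cite{LW} constructed discrete invariants on Kisin varieties, and Booher and Levin \cite{BL} treated the Fontaine--Laffaille range. Over a fixed base field, Kisin's conjectural description of the components fails in higher rank \cite{CN}. The problem for $G$ does not reduce to the one for $GL_n$: a deformation in $GL_n$ need not preserve any tensor, and distinct components for $G$ can merge in $GL_n$ (see Section 3).

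As in \cite{Ki3}, we connect points of a Kisin variety and lift the paths to characteristic zero. If $\mu$ is not minuscule, the lifted Kisin modules do not come from crystalline representations, and the locus of those that do is poorly understood. We do not study this locus. Instead we show that a family of Kisin modules can be approximated by a family of crystalline representations of a smaller Galois group. The reason is Colmez's theorem that $\Kb$ is dense in $B_{\dR}^+$ \cite{Col}.

As applications, we extend (2) in the crystalline case to all linear algebraic groups, and we prove a form of Kisin's conjecture after base change for every $G$ and $\mu$.

\subsection*{Notation}
The prime $p$ is arbitrary. Let $K_0$ be the maximal unramified subfield of $K$, $f=[K_0:\Qp]$ and $q=p^f$. Let $\pi$ be a uniformizer of $K$ with minimal polynomial $E(u)$ over $K_0$. Let $C$ be the completion of $\Kb$, with $|p|=p^{-1}$. We fix $\pi^\flat=(\pi,\pi^{1/p},\ldots)\in C^\flat$ and a compatible system of roots of $\pi^\flat$ of all orders. This determines roots $\pi^{1/m}$. A \emph{Kummer extension} of $K$ is a field $K_1(\pi^{1/m})$ with $K_1/K$ finite unramified, equipped with the uniformizer $\pi^{1/m}$.

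The coefficient field $L\subset\Qb$ is finite over $\Qp$, with integers $\cO$ and residue field $\F$. We enlarge it whenever necessary, and ``connected'' means geometrically connected. The letter $R$ denotes a reduced affinoid $L$-algebra with its spectral norm. We write $R^\circ$ and $R^{\circ\circ}$ for its power-bounded and topologically nilpotent elements. Points of rigid spaces are classical points.

We fix a closed embedding $G\subset GL_d$ over $\Z_p$ and put $\fg=\Lie G$. For $J\subset\Delta$, let $W_J$ be the group generated by the reflections in $J$, and let $\lambda_J$ be the $W_J$-average of $\lambda\in X_*(T)_{\mathbb Q}$. Fontaine's functors are covariant. The filtration $\mathrm{Fil}_\mu$ has as $i$-th step the sum of the $\mu$-weight spaces of weights $\geq i$. For semistable $\rho$, the Newton point is $1/f$ times the dominant valuation of the semisimple part of $\varphi^f$. It does not change under base extension, so it is defined for all de Rham $\rho$.

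\section{Preliminaries}

For the spaces $X^{\cris}_K$ and $X^{\st}_K$ and the smoothness of the former, see \cite{Ki2,BG}. They are rigid generic fibers of quotients of the universal lifting ring. We consider representations of open subgroups of $\Gamma_K$ with the Hodge type induced by $\mu$. We write $\rho_1\sim\rho_2$ (resp.\ $\rho_1\sim_{\st}\rho_2$) if they lie on the same connected component of $X^{\cris}_{K'}$ (resp.\ $X^{\st}_{K'}$) for some $K'$, and hence for all larger $K'$. A \emph{class} is an equivalence class for $\sim$. A crystalline (resp.\ semistable) \emph{family} is a continuous homomorphism $\Gamma_{K'}\to G(R)$ whose specializations are all crystalline (resp.\ semistable) of type $\mu$.

For a Banach $\Qp$-algebra $S$, put $G(S)_{<1}=\{x\in G(S):\|x-1\|<1\}$. Coordinates on the formal group of $G$ over $\Z_p$ identify this group with the open unit ball of $S^{\dim G}$, preserving the distance to the origin. In these coordinates the group law is addition, up to terms of degree $\geq2$ with integral coefficients.

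\begin{lem}\label{family}
The members of a crystalline (resp.\ semistable) family over a connected affinoid are equivalent for $\sim$ (resp.\ $\sim_{\st}$). Conjugate representations are equivalent.
\end{lem}

\begin{proof}
On an open subgroup the family takes values in $G(R)_{<1}$, so it defines a morphism to the deformation space. For the second claim, $G(\Qb)$ is generated by the torus and the root groups, and each of their elements lies in a connected affinoid of $G$ containing $1$.
\end{proof}

\begin{lem}\label{invariant}
The set $J(\rho)$ is constant on the connected components of $X^{\st}_K$.
\end{lem}

\begin{proof}
Let $V$ be the irreducible representation of highest weight $\chi$. The largest slope of $D=D_{\st}(V\circ\rho)$ is $\langle\chi,\nu(\rho)\rangle$. Weak admissibility, applied to a rank one quotient of this slope, gives $\langle\chi,\nu(\rho)\rangle\leq\langle\chi,\bar\mu\rangle$. This is the inequality used to define $J(\rho)$.

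Take for $\chi$ a positive multiple of the fundamental weight of $\alpha\in\Delta$, and take $c\in L$ of valuation $f\langle\chi,\bar\mu\rangle$. The characteristic polynomial of $c\varphi^{-f}$ on $D$ is integral, and $\alpha\notin J(\rho)$ if and only if one of its non-leading coefficients is a unit. By \cite[Theorem 2.5.5]{Ki2}, these coefficients come from the semistable lifting ring with $p$ inverted. Let $\Lambda$ be the normalization of an irreducible component of this $\cO$-flat ring. The coefficients lie in $\Lambda$ by \cite[Proposition 7.3.6]{dJ}. As $\Lambda$ is local, each of them is a unit at all points of the component or at none.
\end{proof}

Next we recall some period rings from \cite{FF}. For $s>0$, put $|\sum p^n[x_n]|_s=\max_n p^{-n}|x_n|^s$ on $W(\cO_{C^\flat})[1/p,1/[\pi^\flat]]$. For a compact interval $I$, let $B_I$ be the completion for $\sup_{s\in I}|\cdot|_s$. Frobenius is an isometry $B_I\cong B_{p^{-1}I}$. From now on
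\[
 r=2/3,\qquad I=[r,pr],\qquad B_r=B_{[r,r]}.
\]
Restriction and $\varphi$ give two maps $B_I\to B_r$. Equations involving $\varphi$ for elements of $B_I$ are understood in $B_r$. We use the following facts, where $t$ is the cyclotomic period.
\begin{itemize}
\item Each of $t$ and $E([\pi^\flat])$ generates the kernel of $\theta:B_I\to C$, and $B_I/t^n\cong B_{\dR}^+/t^n$ as Banach algebras. Both elements are invertible at the two ends of $I$, and $E([\pi^\flat])$ is invertible on any interval not containing $1$.
\item We have $B_I^{\varphi=1}=\Qp$. For an isocrystal $D$, we have $(B_I[1/t]\otimes D)^{\varphi=1}=(B_{\cris}\otimes D)^{\varphi=1}$ inside $B_{\dR}\otimes D$.
\end{itemize}
We put $B_{I,R}=B_I\widehat\otimes_{\Qp}R$ with the tensor norm, and similarly for other intervals. We also put $B^+_{\dR,R}=\varprojlim B_{I,R}/t^n$. As $R$ has an orthonormal basis over $\Qp$ for an equivalent norm, $t$ is not a zero divisor in $B_{I,R}$, we have $B_{I,R}/t^n=(B_{\dR}^+/t^n)\widehat\otimes R$, and $B_{I,R}^{\varphi=1}=R$.

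The next lemma is a form of the openness of the \'etale locus; compare \cite{KL}.

\begin{lem}\label{lang}
Every $c\in G(B_{r,R})_{<1}$ equals $h^{-1}\varphi(h)$ for some $h\in G(B_{I,R})_{<1}$.
\end{lem}

\begin{proof}
First we solve $\varphi(y)-y=x$ for $x\in B_r$, with $|y|_I\leq|x|_r$. Let $x=p^n[a]$. If $|a|<1$, take $y=-\sum_{i\geq0}p^n[a^{p^i}]$. If $|a|\geq1$, choose $a'$ with $a'^p-a'=a$ and take $y=p^n[a']$. Then $|a'|^p=|a|$, so $|y|_I\leq|x|_r$ and $|\varphi(y)-y-x|_r\leq|x|_r/p$. Finite Teichm\"uller expansions are dense, so successive approximation gives the solution in general.

By the definition of the tensor norm, the equation is also solvable over $R$, with $\|y\|<\delta$ if $\|x\|<\delta$. Suppose $\|c-1\|<\delta<1$. Solving for the formal coordinates of $c$ gives $h_1$ with $\|h_1-1\|<\delta$ and $\|h_1c\varphi(h_1)^{-1}-1\|<\delta^2$. We repeat this and put $h=\cdots h_2h_1$.
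\end{proof}

We write $B_{\st}=B_{\cris}[\ell]$ with $N\ell=-1$, and embed it in $B_{\dR}$ by $\ell=\log([\pi^\flat]/\pi)$. A \emph{triple} $(b,N,\kappa)$ over $R$ consists of
\[
 b\in G(\Qp^{\mathrm{nr}}\otimes R),\quad N\in\fg\otimes\Qp^{\mathrm{nr}}\otimes R,\quad\kappa\in G(\Kb\otimes R)
\]
with $N=p\Ad(b)\varphi(N)$. The tensor products are not completed, so a triple is defined over a finite extension $K'$. At each point of $R$ it attaches to each representation of $G$ a filtered $(\varphi,N)$-module over $K'$, with Frobenius $b\varphi$ and filtration $\kappa^{-1}\mathrm{Fil}_\mu$. Here $\mu$ is viewed as a cocharacter over $K\otimes L=\prod_\tau L$.

A \emph{period datum} over $R$ is a pair $(b,\gamma)$, where $b\in G(\Qp^{\mathrm{nr}}\otimes R)$, $\gamma\in G(B^+_{\dR,R})$ and $\theta(\gamma)\in G(\Kb\otimes R)$, such that some $g\in G(B_{I,R}[1/t])$ satisfies
\begin{equation}\label{period}
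 \varphi(g)=gb,\qquad g\in G(B^+_{\dR,R})\,\mu(t)\,\gamma .
\end{equation}
The coset does not change if $t$ is replaced by another uniformizer of $B^+_{\dR}$.

A semistable representation is described by a triple $(b,N,\kappa)$ over $L$. Write its comparison isomorphism as $\exp(\ell N)g^{-1}$. In every representation of $G$, the columns of $g^{-1}$ lie in $(B_{\cris}\otimes D)^{\varphi=1}$. Compatibility with the filtration says that $g\exp(-\ell N)\in G(B^+_{\dR,L})\mu(t)\kappa$. Thus $(b,\kappa\exp(\ell N))$ is a period datum. The following proposition is an approximate converse.

\begin{prop}\label{approx}
Let $(b,\gamma)$ be a period datum over $R$, put $\kappa=\theta(\gamma)$, and let $N$ be such that $(b,N,\kappa)$ is a triple. Write
\[
 \gamma\exp(-\ell N)=\exp(\eta)\kappa,\qquad\eta\in\fg\otimes tB^+_{\dR,R}.
\]
There are elements $\eta'\in\fg\otimes\Kb\otimes R$ arbitrarily close to $\eta$. If $\eta'$ is close enough, there is a semistable family over $R$ described at every point by the triple $(b,N,\exp(\eta')\kappa)$.
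\end{prop}

\begin{proof}
The first claim holds because $\Kb$ is dense in $B^+_{\dR}$ \cite{Col}.

Choose $n$ such that $\mu(t)x\mu(t)^{-1}\in G(B^+_{\dR,R})$ whenever $x\equiv1\bmod t^n$. Let $\eta'$ tend to $\eta$. Then $\theta(\eta')$ tends to $0$, so $\exp(\eta')$ converges in $G(K'\otimes R)$ for a field of definition $K'$ of $\eta'$. Put $\kappa'=\exp(\eta')\kappa$ and $\gamma'=\kappa'\exp(\ell N)$. Over the Banach algebra $B_{I,R}/t^n$ the matrix $\eta$ is nilpotent, so the exponential series is convergent and continuous near $\eta$. Hence $\gamma^{-1}\gamma'$ tends to $1$ in $G(B_{I,R}/t^n)$. By the open mapping theorem applied to its formal coordinates, it has a lift $\varepsilon\in G(B_{I,R})$ which also tends to $1$.

Take $g$ as in \eqref{period}. We have
\[
 \varphi(g\varepsilon)=c\,g\varepsilon\,b,\qquad c=gb\,\varphi(\varepsilon)\,b^{-1}\varepsilon^{-1}g^{-1}\in G(B_{r,R}),
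\]
and $c$ tends to $1$. Once $\|c-1\|<1$, Lemma \ref{lang} gives $h$ with $\varphi(h)c=h$. Then $g'=hg\varepsilon$ satisfies \eqref{period} for $(b,\gamma')$.

Let $K'$ be a field of definition of $(b,N,\kappa')$, and put $g''=g'\exp(-\ell N)$. For $\sigma\in\Gamma_{K'}$, define
\[
 \rho(\sigma)=g''\sigma(g'')^{-1}=g'\exp\bigl((\sigma\ell-\ell)N\bigr)\sigma(g')^{-1}.
\]
As $\sigma\ell-\ell\in\Z_pt$, the last expression is a $\varphi$-invariant element of $G(B_{I,R}[1/t])$. It has no pole at $t$, because $g''\in G(B^+_{\dR,R})\mu(t)\kappa'$ and $\sigma$ fixes $\kappa'$. So $\rho(\sigma)\in G(R)$, and the cocycle $\rho$ is a homomorphism. It is continuous because the action on $B_{I,R}$ is continuous.

At a point of $R$ and in any representation of $G$, the columns of $g'^{-1}$ lie in $(B_{\cris}\otimes D)^{\varphi=1}$. Applying this also to the dual representation, we see that $g''^{-1}$ is an isomorphism over $B_{\st}$ from $\rho$ to $D$. It respects the Galois action, $\varphi$, $N$ and the filtration. This proves the claim.
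\end{proof}

\begin{lem}\label{monodromy}
For every de Rham $\rho$ there is a crystalline $\rho'$ with $\rho\sim_{\st}\rho'$.
\end{lem}

\begin{proof}
By the $p$-adic monodromy theorem we may assume that $\rho$ is semistable, with triple $(b,N,\kappa)$. Apply Proposition \ref{approx} over $L\langle s\rangle$ to the constant datum $(b,\kappa\exp(\ell N))$ and the operator $sN$. Then $\eta=(1-s)\ell\Ad(\kappa)N$. We take $\eta'=(1-s)a\Ad(\kappa)N$ with $a\in\Kb$ close to $\ell$. The resulting family is conjugate to $\rho$ at $s=1$ and is crystalline at $s=0$.
\end{proof}

Let $(b,\gamma)$ be a period datum over $L$. Proposition \ref{approx} with $N=0$ gives a crystalline representation for each $\eta'$ close to $\eta$. Two sufficiently close choices $\eta',\eta''$ give the same class, as we see by using $\eta'+s(\eta''-\eta')$ over $L\langle s\rangle$. We denote this class by $[b,\gamma]$. If $\gamma\in G(\Kb\otimes L)$, it is the class of the representation with triple $(b,0,\gamma)$.

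\begin{lem}\label{class}
\begin{enumerate}
\item All specializations of a period datum over a connected affinoid have the same class.
\item We have $[a^{-1}b\varphi(a),\gamma a]=[b,\gamma]$ for $a\in G(K_0\otimes L)$.
\item The class $[b,\gamma]$ depends only on $b$ and the coset $G(B^+_{\dR,L})\mu(t)\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (1) follows from Proposition \ref{approx} and Lemma \ref{family}. In (2), the same $\eta'$ gives isomorphic filtered modules.

For (3), let $Q$ be the group of $x\in G(B^+_{\dR,L})$ with $\mu(t)x\mu(t)^{-1}\in G(B^+_{\dR,L})$. We must compare $\gamma$ with $x\gamma$, where $x\in Q$ and $x_0=\theta(x)\in G(\Kb\otimes L)$. The element $x_0$ preserves $\mathrm{Fil}_\mu$. So $x_0\in Q$, and $[b,x_0\gamma]=[b,\gamma]$ because we can use the same approximating filtration. Write $x=\exp(\eta_0)x_0$. The polar part of $\mu(t)\exp(s\eta_0)\mu(t)^{-1}$ is polynomial in $s$ and vanishes for $s\in\Z$, so it is zero. Hence $(b,\exp(s\eta_0)x_0\gamma)$ is a period datum over $L\langle s\rangle$, and (1) applies.
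\end{proof}

For an $\cO$-algebra $\Lambda$, put
\[
 \fS_\Lambda=(\cO_{K_0}\otimes_{\Z_p}\Lambda)[[u]]=\prod_{j\in\Z/f}\Lambda[[u]].
\]
The embeddings of $K_0$ are numbered so that $\varphi(a)_j=a_{j-1}(u^p)$. Put $z=u-\pi$. A \emph{Kisin matrix} over $R$ is an element $A\in G(\fS_{R^\circ}[1/E])$ such that
\begin{itemize}
\item[(a)] $A\in G((K\otimes R)[[z]])\,\mu(z)\,G((K\otimes R)[[z]])$;
\item[(b)] $A\equiv h^{-1}\varphi(h)\bmod R^{\circ\circ}$ for some $h\in G(\fS_{R^\circ}[1/u])$.
\end{itemize}
By the Cartan decomposition and the smoothness of $G$, the map $G(\fS_\cO[1/u])\to G(\fS_\F[1/u])$ is surjective. So for $R=L$, condition (b) says that the reduction of $A$ defines the trivial \'etale $\varphi$-module with $G$-structure.

Put $b=A(0)$. On the disc $|u|\leq|\pi|^{pr}$, the limit
\[
 Y=\lim_n A\varphi(A)\cdots\varphi^n(A)\,\bigl(b\varphi(b)\cdots\varphi^n(b)\bigr)^{-1}
\]
exists in $G$. Indeed, the products and their inverses grow at most exponentially in $n$, while $\varphi^n(A)-\varphi^n(b)$ is bounded and divisible by $u^{p^n}$. It is the unique solution of $A\varphi(Y)=Yb$ with $Y(0)=1$. The series $\varphi(Y)$ converges for $|u|\leq|\pi|^r$. By (a) we can choose $\gamma\in G((K\otimes R)[[z]])$ with
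\begin{equation}\label{gamma}
 A\varphi(Y)b^{-1}\in G((K\otimes R)[[z]])\,\mu(z)\,\gamma .
\end{equation}
We map all these rings to the period rings by $u\mapsto[\pi^\flat]$. Then $z$ becomes a uniformizer of $B^+_{\dR}$, and $\theta(\gamma)\in G(K\otimes R)$.

\begin{lem}\label{datum}
The pair $(b,\gamma)$ is a period datum.
\end{lem}

\begin{proof}
Take $h$ as in (b). Then $hA\varphi(h)^{-1}=1+(uE)^{-m}c$ for some $m$ and some matrix $c$ of power series with coefficients in $R^{\circ\circ}$. The norms of the elements of $R^{\circ\circ}$ are bounded away from $1$, while $|(uE)^{-1}|_s\to1$ as $s\to0$. So for large $n$, Lemma \ref{lang}, transported by $\varphi^n$, applies to $hA\varphi(h)^{-1}$. Multiplying the solution on the right by $h$, we get $H_n\in G(B_{p^{-n}I,R})$ with $\varphi(H_n)=H_nA$ at $s=p^{-n}r$.

If $n\geq1$, then $A\in G(B_{p^{-n}I,R})$. Put $H_{n-1}=\varphi^{-1}(H_nA)$. It agrees with $H_n$ at $s=p^{1-n}r$, so it satisfies the same equation there. Descending, we obtain $H\in G(B_{I,R})$ with $\varphi(H)=HA$. Put $g=HA\varphi(Y)b^{-1}$. At $s=pr$ we have $g=HY$, so $\varphi(g)=HA\varphi(Y)=gb$. The second condition in \eqref{period} follows from \eqref{gamma}.
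\end{proof}

For $R=L$ we put $[A]=[b,\gamma]$. By Lemma \ref{class}, this is independent of the choice of $\gamma$, and it is constant on the specializations of a Kisin matrix over a connected affinoid. For $a\in G(\fS_\cO)$ we have $[a^{-1}A\varphi(a)]=[A]$, since $Y$ is replaced by $a^{-1}Ya(0)$. Over a Kummer extension of ramification index $m$, the matrix $A(u^m)$ is a Kisin matrix with the same period datum, and hence with the same class.

\begin{lem}\label{kisin}
If $\rho:\Gamma_K\to G(\cO)$ is crystalline of type $\mu$ with trivial reduction, then its class is $[A]$ for a Kisin matrix $A$ over $L$.
\end{lem}

\begin{proof}
We use Kisin's covariant tensor functor $\mathfrak M$ from crystalline lattices to finite free $\varphi$-modules over $\cO_{K_0}[[u]]$; see \cite[\S1.2]{Ki1} and \cite[Theorem 1.2.1]{Ki4}. The $p$-adic completion of $\mathfrak M[1/u]$ is Fontaine's \'etale $\varphi$-module, and $\mathfrak M/u\mathfrak M[1/p]$ is $D=D_{\cris}$. By construction, $\mathfrak M$ is identified on the open unit disc with a $\varphi$-equivariant modification of the constant bundle $D$, and its completion at $z=0$ is $\sum_i z^{-i}\mathrm{Fil}^iD_K[[z]]$.

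The tensor functor $V\mapsto\mathfrak M(V\circ\rho)$ is exact away from the closed points of $\fS_\cO$, so it defines a $G$-torsor there. As in \cite[\S1.3]{Ki4}, this torsor extends to $\fS_\cO$ by \cite[Th\'eor\`eme 6.13]{CS}, and it is trivial by Lang's theorem and smoothness. Let $A$ be the Frobenius in a trivialization. It satisfies (b) because the reduction of $\rho$ is trivial. Let $(b,0,\kappa)$ be the triple of $\rho$ in the induced trivialization of $D$. The identification above is given by $Y$, so \eqref{gamma} holds with $\gamma=\kappa$. This gives (a) and the claim.
\end{proof}

\section{Main theorem}

Let $\Gr=LG/L^+G$ be the affine Grassmannian, over $\overline\F_p$ unless stated otherwise, and let $\Gr_{\leq\lambda}$ be its Schubert varieties. Let $d(x,y)$ be the dominant cocharacter giving the relative position of $x,y\in\Gr$. We write $\varphi$ for the map $u\mapsto u^p$ on $\Gr$. In the dominance order we have
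\[
 d(\varphi x,\varphi y)=p\,d(x,y),\qquad d(x,x'')\leq d(x,x')+d(x',x'').
\]
Let $\Sigma_j$ be the set of embeddings of $K$ above the $j$-th embedding of $K_0$, and put $\lambda_j=\sum_{\tau\in\Sigma_j}\mu_\tau$. The Kisin variety of the trivial representation is the projective variety
\[
 \sC_K=\{(h_j)\in\Gr^{\Z/f}: d(h_j,\varphi h_{j-1})\leq\lambda_j\text{ for all }j\}.
\]
A Kummer extension $K'$ of ramification index $m$ gives a map $\sC_K\to\sC_{K'}$, by repeating the coordinates periodically and substituting $u^m$ for $u$.

Let $\cI$ be the standard Iwahori group, and let $P_s$ be the parahoric group of a simple affine reflection $s$. For a word $s_1\cdots s_l\omega$ with $\omega$ of length zero, the Demazure variety $P_{s_1}\times^{\cI}\cdots\times^{\cI}P_{s_l}/\cI$ maps to $\Gr$ by $(p_i)\mapsto p_1\cdots p_l\omega$. We recall a well-known fact.

\begin{lem}\label{fiber}
These maps have connected fibers. So do the convolution maps to $\Gr$ from twisted products of Schubert varieties, or of the varieties $L^+G\times^{\cI}D$ with $D$ a Demazure variety.
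\end{lem}

\begin{proof}
First consider the map to $LG/\cI$ for a word that is not necessarily reduced. We may take $\omega=1$. The fiber over $x$ is the inverse image of the line $xP_{s_l}/\cI$ under the map for $s_1\cdots s_{l-1}$. The image of the latter map is closed and $\cI$-stable, so it meets the line in the empty set, a point, or the whole line. By induction and properness, the nonempty fibers are connected.

Each variety in the statement is the image, compatibly with the maps to $\Gr$, of the variety of a word ending with a reduced expression of the longest element of the finite Weyl group. Here we move the elements of length zero to the left. The image of that variety in $LG/\cI$ is a union of fibers of $LG/\cI\to\Gr$, and the claim follows.
\end{proof}

We say that a Kisin matrix over $L$ \emph{lies above} $h\in\sC_K$ if its reduction is $\tilde h^{-1}\varphi(\tilde h)$ for a representative $\tilde h$ of $h$.

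\begin{prop}\label{lift}
There is a Kisin matrix above every point $h\in\sC_K(\overline\F_p)$, and its class depends only on the connected component of $h$.
\end{prop}

\begin{proof}
The choice of $\tilde h$ does not matter, since $[a^{-1}A\varphi(a)]=[A]$. A component of $\sC_K$ lies in the image of a product of Demazure varieties, and its inverse image there is connected by Lemma \ref{fiber}. This product is covered by affine spaces $\mathbb A^M$. On each of them the map to $\Gr^{\Z/f}$ is given by a product of root elements and Weyl elements, hence by an element $h\in G(\Z_p[\mathbb A^M][u^{\pm1}])^{\Z/f}$. So let $S\subset\mathbb A^M_\F$ be a connected reduced closed subscheme with $h(S)\subset\sC_K$, and put $\bar A=h^{-1}\varphi(h)|_S$. It suffices to show that each $\bar A_s$ with $s\in S(\overline\F_p)$ lifts to a Kisin matrix, and that all these lifts have the same class.

We first construct a smooth parameter space. Put $z_\tau=u-\tau(\pi)$. Let $D_\tau$ be the $\cO$-scheme $L^+G\times^{\cI}D$ in the loop variable $z_\tau$, where $D$ is the Demazure variety of a reduced expression of $z_\tau^{\mu_\tau}$. It is smooth and projective with irreducible geometric fibers, and it maps onto $\Gr_{\leq\mu_\tau}$. For $p$-adically complete $\Lambda$ we have $\Lambda[[z_\tau]]=\Lambda[[u]]$, so the same group $L^+G$ acts on the $p$-adic completions of all the $D_\tau$. Order each $\Sigma_j$, form the twisted product of these completions over $\tau\in\Sigma_j$, and let $\cD$ be the product over $j$.

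Since $LG\to\Gr$ has Zariski local sections, $\cD$ is locally isomorphic to the completion of $\prod_\tau D_\tau$. On such a chart the sections give $A_\tau\in G(\Lambda[[u]][1/z_\tau])$, and we put
\[
 A^\circ=\Bigl(\prod_{\tau\in\Sigma_j}A_\tau\Bigr)_j\in G(\fS_\Lambda[1/E]).
\]
This is independent of the chart up to right multiplication by $G(\fS_\Lambda)$. In characteristic zero the points $\tau(\pi)$, $\tau\in\Sigma_j$, are distinct. So $A^\circ$ satisfies (a) at a point exactly when each $A_\tau$ lies in the open Schubert cell. The special fiber $\cD_\F$ maps onto $\prod_j\Gr_{\leq\lambda_j}$ with connected fibers. Therefore the reduced scheme
\[
 Z=\{(x,s)\in\cD_\F\times S: A^\circ(x)\in\bar A_s\,(L^+G)^{\Z/f}\}
\]
maps onto $S$ and is connected.

For $\zeta=(x,s)\in Z(\overline\F_p)$, let $\mathcal A(\zeta)$ be the set of Kisin matrices with reduction $\bar A_s$ that lie in $A^\circ(\tilde x)G(\fS_\cO)$ for some lift $\tilde x\in\cD(\cO)$ of $x$. We claim that every Kisin matrix $A$ with reduction $\bar A_s$ lies in some $\mathcal A(\zeta)$. Let $\tau$ be the first element of $\Sigma_j$. The expansion of $A_j$ at $z_\tau=0$ gives an $L$-point of $\Gr_{\leq\mu_\tau}$. After enlarging $L$, it lifts to $D_\tau(L)=D_\tau(\cO)$. For the corresponding $A_\tau$, neither $A_\tau^{-1}A_j$ nor its inverse has a pole at $z_\tau$. We continue with the remaining elements of $\Sigma_j$ and end with an element of $G(\cO[[u]])$. This proves the claim.

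Now let $\Spf\Lambda\subset\cD\times\widehat{\mathbb A}^M$ be an affine open which lies over a chart and meets $Z$ in a nonempty connected scheme $Z_0$. Such opens cover $Z$. So it is enough to prove that the sets $\mathcal A(\zeta)$ for $\zeta\in Z_0$ are nonempty and all give the same class.

Let $\Lambda'$ be the completion of $\Lambda$ along $Z_0$. Over $Z_0$ we have $\bar A=A^\circ\bar y$ with $\bar y\in G(\fS_{\cO(Z_0)})$. By smoothness, $\bar y$ lifts to $y\in G(\fS_{\Lambda'})$. Put $A=A^\circ y$. The rigid generic fiber $\mathcal T$ of $\Spf\Lambda'$ is smooth, and it is connected by \cite[Lemma 7.3.5]{dJ}. The locus $\mathcal T^\circ$ where $A$ satisfies (a) is the complement of a nowhere dense analytic subset. Hence it is connected, and it meets the residue ball of every $\zeta\in Z_0$. In particular $\mathcal A(\zeta)\neq\emptyset$.

The orbit map from $L^+G$ to a Schubert cell has Zariski local sections. So $\mathcal T^\circ$ has an admissible covering by affinoids over which (a) holds. Condition (b) also holds there, with the given $h$, because the ideal of $Z_0$ becomes topologically nilpotent. By Lemmas \ref{datum} and \ref{class}, the class $[A(w)]$ is independent of $w\in\mathcal T^\circ$.

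Finally, any element of $\mathcal A(\zeta)$ has the form $A(w)y'$, with $w\in\mathcal T^\circ$ and with $y'\in G(\fS_\cO)$ reducing to $1$. Multiplying the formal coordinates of $y'$ by a variable $v$, we get a Kisin matrix over $L\langle v\rangle$ joining $A(w)$ to $A(w)y'$. So these have the same class.
\end{proof}

We now connect points of the Kisin variety. Put
\[
 \lambda_K=\sum_{i=0}^{f-1}p^i\lambda_{-i},\qquad\sC'_K=\{x\in\Gr:d(x,\varphi^fx)\leq\lambda_K\}.
\]
By the triangle inequality, $h\mapsto h_0$ maps $\sC_K$ to the projective variety $\sC'_K$. For affine Deligne--Lusztig varieties, the fibers of the analogous map are convolution fibers \cite[\S3.1]{Zhu}. This fails here because $\varphi$ is not surjective. We compensate by a wildly ramified extension.

\begin{lem}\label{norm}
Let $h,h'\in\sC_K$. If $h_0$ and $h'_0$ lie on the same connected component of $\sC'_K$, then $h$ and $h'$ lie on the same connected component of $\sC_{K'}$, where $K'=K(\pi^{1/q})$.
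\end{lem}

\begin{proof}
Consider
\[
 \widetilde{\sC}=\{(x_0,\ldots,x_f): x_f=\varphi^fx_0,\ d(x_i,x_{i+1})\leq p^i\lambda_{-i}\text{ for }0\leq i<f\}.
\]
The projection to $x_0$ is a proper surjection onto $\sC'_K$, with connected fibers by Lemma \ref{fiber}. So the points $(\varphi^ih_{-i})_i$ and $(\varphi^ih'_{-i})_i$ lie on the same component of $\widetilde{\sC}$. The bounds defining $\sC_{K'}$ are $q\lambda_j$. Hence placing $\varphi^{f-i}x_i$ in the coordinate $-i$ defines a morphism $\widetilde{\sC}\to\sC_{K'}$. It sends our two points to $(\varphi^fh_j)_j$ and $(\varphi^fh'_j)_j$, which are the images of $h$ and $h'$.
\end{proof}

For $J\subset\Delta$, the equations $pa_{j-1}-a_j=(\lambda_j)_J$ have a unique solution $(a_j)$ in $X_*(T)_{\mathbb Q}^{\Z/f}$, and $a_0=(\lambda_K)_J/(q-1)$. After a Kummer extension of sufficiently divisible ramification index, $h^J=(u^{a_j})_j$ is a point of the Kisin variety. These points are compatible with further Kummer extensions.

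\begin{prop}\label{connect}
For every $h\in\sC_K$, there are an admissible $J$ and a Kummer extension $K'$ such that $h$ and $h^J$ lie on the same connected component of $\sC_{K'}$.
\end{prop}

\begin{proof}
The connected group $G$ acts on $\sC'_K$ by left multiplication. As in \cite{BLL}, we pass to a torus fixed point. The component of $h_0$ contains a point $u^\nu$, and we may take $\nu$ dominant. Then $(q-1)\nu\leq\lambda_K$, so
\[
 \delta=\frac{\lambda_K}{q-1}-\nu=\sum_{\alpha\in J}c_\alpha\alpha^\vee\qquad(c_\alpha>0)
\]
for some $J\subset\Delta$. Note that $\nu_J=(\lambda_K)_J/(q-1)$. Adjoining $\pi^{1/m}$ multiplies $\nu$, $\delta$ and $\lambda_K$ by $m$. So we may assume that $h^J$ is defined over $K$, and that $\nu-\nu_J$ is an integral combination of the coroots in $J$.

Let $M$ be the standard Levi subgroup with simple roots $J$, and let $S\subset\Gr$ be the Schubert variety of $M$ attached to $\nu$. It is irreducible, and it contains $u^\nu$ and $u^{\nu_J}=h^J_0$. Let $K_n/K$ be the unramified extension of degree $n$. Then $\lambda_{K_n}=(q^n-1)(\nu+\delta)$, and $\sC'_K\subset\sC'_{K_n}$ by the triangle inequality.

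Let $w$ be the longest element of $W_J$. For $x\in S$, the triangle inequality for $M$ through the base point bounds the $M$-relative position of $x$ and $\varphi^{fn}x$ by $q^n\nu-w\nu$. We have
\[
 \lambda_{K_n}-(q^n\nu-w\nu)=(q^n-1)\delta-(\nu-w\nu).
\]
For large $n$ this is a non-negative integral combination of the coroots in $J$, and then $S\subset\sC'_{K_n}$. Thus $h_0$ and $h^J_0$ lie on the same component of $\sC'_{K_n}$, and Lemma \ref{norm} applies over $K_n$.

If a connected component of $J$ is orthogonal to $\bar\mu$, it is orthogonal to every $\mu_\tau$, and removing it does not change $h^J$. So we may take $J$ admissible.
\end{proof}

\begin{lem}\label{diagonal}
Let $J$ be admissible. The class of the Kisin matrices above $h^J$ contains a $T$-valued crystalline representation $\rho_J$ with $J(\rho_J)=J$.
\end{lem}

\begin{proof}
After a Kummer extension of ramification index divisible by $|W_J|$, we can choose $w_\tau\in W_J$ with $\sum_{\tau\in\Sigma_j}w_\tau\mu_\tau=(\lambda_j)_J$ for all $j$. Then
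\[
 A_j=\prod_{\tau\in\Sigma_j}(u-\tau(\pi))^{w_\tau\mu_\tau}
\]
defines a Kisin matrix above $h^J$. The elements $b$ and $Y$ lie in $T$, and the element $g$ in Lemma \ref{datum} can be constructed in $T$. In \eqref{gamma} we may take the constant $\gamma=(\dot w_\tau^{-1})_\tau$. So $[A]$ contains the $T$-valued crystalline representation $\rho_J(\sigma)=g\sigma(g)^{-1}$.

Its Frobenius $\varphi^f$ is $\prod_jA_j(0)$, whose valuation is $f\bar\mu_J$. This is dominant, so $\nu(\rho_J)=\bar\mu_J$. The coefficients of $\bar\mu-\bar\mu_J$ are obtained from $(\langle\alpha,\bar\mu\rangle)_{\alpha\in J}$ by applying the inverse Cartan matrix of $J$. That matrix has positive entries on each connected component. As $J$ is admissible, all the coefficients are positive.
\end{proof}

\begin{thm}\label{main}
Let $\rho$ be a potentially crystalline (resp.\ de Rham) representation of type $\mu$. Then $J(\rho)$ is admissible, and $\rho$ is equivalent for $\sim$ (resp.\ $\sim_{\st}$) to a $T$-valued crystalline representation. Two such representations $\rho_1,\rho_2$ are equivalent if and only if $J(\rho_1)=J(\rho_2)$. Every admissible subset occurs over some finite extension of $K$.
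\end{thm}

\begin{proof}
Equivalent representations have the same $J$ by Lemma \ref{invariant}. By Lemma \ref{monodromy}, it remains to treat the potentially crystalline case. Enlarging $K$, we may assume that $\rho_1$ and $\rho_2$ are crystalline, take values in $G(\cO)$ and have trivial reduction.

By Lemma \ref{kisin}, the class of $\rho_i$ is the class of a Kisin matrix above a point $h^{(i)}\in\sC_K$. By Proposition \ref{connect}, over a Kummer extension $h^{(i)}$ lies on the component of $h^{J_i}$ for an admissible $J_i$. Classes do not change under Kummer extensions. So Proposition \ref{lift} and Lemma \ref{diagonal} give $\rho_i\sim\rho_{J_i}$. Then $J_i=J(\rho_i)$ by Lemma \ref{invariant}. Thus $J(\rho_1)=J(\rho_2)$ implies $\rho_1\sim\rho_2$. The last claim is contained in Lemma \ref{diagonal}.
\end{proof}

\section{Application}

We first remove the assumption that the group is reductive. A homomorphism to a linear algebraic group is called crystalline if it is crystalline in every algebraic representation.

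\begin{thm}
Let $H$ be a linear algebraic group over $\Qb$, and let $\rho:\Gamma_K\to H(\Qb)$ be potentially crystalline. Then for some finite $K'/K$, the restriction $\rho|_{\Gamma_{K'}}$ is joined to a representation with values in a torus of $H$ by a finite chain of $H$-valued crystalline families over connected affinoids.
\end{thm}

\begin{proof}
We may assume that $H$ is connected and $\rho$ is crystalline. Write $H=U\rtimes G$ with $U$ unipotent and $G$ reductive. Let $\widetilde U$ be the unipotent group whose Lie algebra is free nilpotent on the vector space $\Lie U$, of the same nilpotency class as $U$. Then $\widetilde H=\widetilde U\rtimes G$ maps onto $H$ with unipotent kernel. Scaling the generators gives a family of endomorphisms $e_s$ of $\widetilde H$, for $s\in\mathbb A^1$. Here $e_1$ is the identity and $e_0$ is the projection to $G$.

The functor $D_{\cris}\circ\rho$ is given by an element $b\in H(K_0\otimes\Qb)$ and by filtrations which are split by cocharacters of $H$ \cite{Zie}. Lift $b$ and these cocharacters to $\widetilde H$. We get an exact tensor functor from representations of $\widetilde H$ to filtered $\varphi$-modules. Every representation of $\widetilde H$ is a successive extension of representations of $G$, so all these modules are weakly admissible. By \cite{CF} they are admissible. So we obtain a crystalline $\tilde\rho:\Gamma_K\to\widetilde H(\Qb)$, which lifts $\rho$ after conjugation.

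The image of $e_s\circ\tilde\rho$ in $H$ is a crystalline family over the closed unit disc. It joins $\rho$ to a $G$-valued representation. Now Theorem \ref{main} applies, since two points of a connected rigid space are joined by a chain of connected affinoids.
\end{proof}

In particular, we may take for $H$ the Zariski closure of the image of a potentially crystalline representation $V$. The deformation then preserves every invariant tensor and every subrepresentation of every tensor construction on $V$.

Next we state the result for Kisin varieties.

\begin{thm}
The map $J\mapsto h^J$ is a bijection from the set of admissible subsets of $\Delta$ onto $\varinjlim_{K'}\pi_0(\sC_{K'})$, where $K'$ runs over the Kummer extensions of $K$.
\end{thm}

\begin{proof}
It is surjective by Proposition \ref{connect}. It is injective by Proposition \ref{lift} and Lemmas \ref{diagonal} and \ref{invariant}.
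\end{proof}

For $GL_n$ with all $\mu_\tau$ equal to $(1^a,0^{n-a})$, an admissible set is empty or is an interval containing the $a$-th simple root. It is determined by the ranks of the \'etale and multiplicative parts. These are the invariants proposed in \cite[2.4.16]{Ki3}.

Finally, we show that an embedding in a general linear group can lose information about the components. Let $G=SO_{2n}$ with $n\geq2$, and let every $\mu_\tau$ be $(a_1,\ldots,a_n)$ with $a_1>\cdots>a_n>0$. Let $J$ be the complement in $\Delta$ of the root $e_{n-1}-e_n$. Then
\[
 \nu(\rho_\Delta)=0,\qquad\nu(\rho_J)=\frac{a_1+\cdots+a_{n-1}-a_n}{n}\,(1,\ldots,1,-1).
\]
In the standard representation, both Newton polygons meet the Hodge polygon only at the end points. By Theorem \ref{main}, $\rho_J$ and $\rho_\Delta$ lie on the same component for $GL_{2n}$ over a large field. For $SO_{2n}$ they lie on different components over every finite extension.

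\end{document}
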